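\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\pa{\partial}
\def\lh{\Lambda_h}
\def\dd{\,\mathrm{d}}
\def\ii{\mathrm{i}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cP{\mathcal{P}}
\def\bt{\mathbf{t}}
\def\bn{\mathbf{n}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Blow-up for the fractional primitive equations]{Finite-time blow-up of the three-dimensional primitive equations with subcritical fractional horizontal dissipation}
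\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The primitive equations (PE) with horizontal dissipation of order $\alpha$ are globally well-posed in two dimensions for every $\alpha>1$, and in three dimensions for $\alpha=2$.

In this paper, we show that $\alpha>1$ does not prevent singularities in three dimensions. For every $N$, and every $\alpha>1$ sufficiently close to $1$, we construct a smooth solution that starts from rest and whose velocity blows up in finite time at a self-similar rate. The force remains bounded in $C^N$ up to the singular time. The growth is driven by the Reynolds stress of Kelvin-Helmholtz waves at the viscous scale.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The primitive equations}
The primitive equations (PE) describe a thin layer of fluid in hydrostatic balance. We study them on $\Omega=\T^2\times[0,1]$, with horizontal dissipation only:
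\begin{subequations}\label{FPE}
\begin{align}
&\pa_tV+V\cdot\nabla V+w\pa_zV+\nabla p+\nu_h\lh^\alpha V=f,\\
&\pa_zp=0,\qquad \nabla\cdot V+\pa_zw=0,\qquad w|_{z=0,1}=0.
\end{align}
\end{subequations}
Here $V\in\R^2$ is the horizontal velocity, $\nabla$ acts on $x\in\T^2$, and $\lh^\alpha=(-\Delta_x)^{\alpha/2}$.

Cao and Titi \cite{CT} proved global well-posedness of the fully viscous 3D PE. Cao, Li and Titi \cite{CLT1,CLT2} showed that the horizontal Laplacian alone is enough. Without viscosity, the Kelvin-Helmholtz instability makes the system ill-posed \cite{Re,HN}, and smooth solutions can break down \cite{CINT,Wo}.

\subsection{Fractional dissipation}
Abdo, Lin and Tan \cite{ALT} asked how much horizontal dissipation separates these two behaviors. For the 2D system they identified $\alpha=1$ as the threshold of local well-posedness, and proved global well-posedness for $\alpha\ge\frac65$. Tan and Ye \cite{TY} lowered this exponent, and Lin and Tan \cite{LT} reached every $\alpha>1$. In two dimensions, therefore, the dissipation that gives local solutions also gives global ones.

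These proofs rely on the maximum principle for $\pa_zV$, which is lost in three dimensions \cite[Remark 4.1]{ALT}. The scaling $V\mapsto\lambda^{\alpha-1}V(\lambda x,z,\lambda^\alpha t)$ still makes bounded velocities subcritical when $\alpha>1$. The question is whether the velocity can become unbounded.

For other fluid models, singularities have recently been produced with regular forces:
\begin{itemize}
\item the porous media equation, with a source bounded in time and smooth in space \cite{CM};
\item the Navier-Stokes equations with dissipation of small order and a force in $L^1_tC^{1,\epsilon}_x$ \cite{CMZ};
\item the Navier-Stokes equations with a smooth force, in the manuscript \cite{OAI}; see also \cite{LR}.
\end{itemize}
These constructions use the three-dimensional or nonhydrostatic structure of their equations, and we know of no way to transfer them to \eqref{FPE}.

\subsection{Main results}
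We show that the two-dimensional picture fails in three dimensions.

\begin{theorem}\label{thm:main}
There is $\beta\in(0,\frac14)$ with the following property. For every $N\in\mathbb N$ there is $\alpha_N\in(1,2)$ such that, for all $\alpha\in(1,\alpha_N)$, $\nu_h>0$ and $T>0$, there exist a force
\[f\in C([0,T];C^N(\Omega))\]
and a solution $(V,p)\in C^\infty(\Omega\times[0,T))$ of \eqref{FPE} with $V(0)=0$ and
\[\|V(t)\|_{L^\infty}\simeq(T-t)^{-\frac\beta{1+\beta}}\qquad\text{as }t\to T.\]
\end{theorem}

The singularity lies on one vertical segment, and the energy stays bounded. Smooth solutions are unique for $\alpha>1$: the difference $u$ of two of them satisfies $\frac{\mathrm d}{\mathrm dt}\|u\|_{L^2}^2+2\nu_h\|\lh^{\alpha/2}u\|_{L^2}^2\lesssim\|u\|_{L^2_zH^{1/2}_x}^2$. Thus no global smooth solution exists for this force.

\begin{table}[ht]
\caption{Large solutions of the fractional PE}
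\renewcommand{\arraystretch}{1.4}
\begin{tabular}{cccc}\hline\hline
 &$1<\alpha<\alpha_N$&$\alpha_N\le\alpha<2$&$\alpha=2$\\\hline\hline
2D&Global \cite{LT}&Global \cite{ALT,TY,LT}&Global\\\hline
3D&Blow-up with $C^N$ force (Theorem \ref{thm:main})&?&Global \cite{CLT1}\\\hline\hline
\end{tabular}
\end{table}

\begin{remark}
The theorem does not cover the whole range $1<\alpha<2$, and it does not give a $C^\infty$ force for a fixed $\alpha$. We claim only continuity of $f$ in time at $t=T$. The unforced problem remains open.
\end{remark}

We build a discretely self-similar mean flow whose residual is a vertical stress $\pa_z\tau$. We then cancel $\tau$ with wave pulses that grow by instability and are removed by viscosity. This overall plan, including a cone condition on the stress, is that of \cite{OAI}. Cancelling a stress with oscillations goes back to convex integration \cite{DS}. We also use the dispersion relation of \cite{Re}, the stress jumps at critical layers of vortex-wave interaction theory \cite{HS}, Orr's mechanism \cite{Orr}, and the H\"ormander bracket condition for localized quasimodes \cite{Zw}.

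The obstacle specific to the PE is that the pressure does not depend on $z$. A Kelvin-Helmholtz mode fills the whole column, and its vertical structure cannot be prescribed. We overcome this in three steps.
\begin{itemize}
\item Tiny vertical \emph{ripples} in the mean flow create a dense family of modes with thin critical layers. Their stress can be prescribed at every height, and the same modes maintain the ripples.
\item A fast modulation of some ripples, carried almost freely by the flow, acts as a \emph{clock} that turns each mode from unstable to stable.
\item The available stresses may form only a thin cone. We show that any open cone with suitable behavior on a few arcs supports self-similar growth.
\end{itemize}

\subsection{Outline of the paper}
Section \ref{sec:pre} sets up notation and the linear theory. Section \ref{sec:cone} constructs the cone of stresses; its key lemma is proved in Appendix \ref{sec:app}. Section \ref{sec:mean} constructs the mean flow. Section \ref{sec:ripple} writes its stress as a superposition of modes, and Section \ref{sec:pulse} turns the modes into pulses. Section \ref{sec:proof} proves Theorem \ref{thm:main}.

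\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
We rescale so that $\nu_h=1$, and put the singular time at $t=0$. Until Section \ref{sec:proof}, $x\in\R^2$ and all functions are periodic in $z\in\T=\R/\Z$. We write $\av V=\int_0^1V\dd z$, and primes denote $z$-derivatives. If $\nabla\cdot\av V=0$, then $w[V]=-\int_0^z\nabla\cdot V$ vanishes at $z=0,1$. The residual is
\[\E_\nu(V,p)=\pa_tV+V\cdot\nabla V+w[V]V'+\nabla p+\nu\lh^\alpha V.\]
Stresses belong to the space $\mathcal X$ of functions $\tau:\T\to\R^2$ for which $\tau/\sin^2\pi z$ is continuous, with norm $\|\tau\|_*=\|\tau/\sin^2\pi z\|_{C^0}$. If a smooth function vanishes at $z=0$ and has zero mean, its primitive lies in $\mathcal X$.

A large parameter $m$ is introduced in Section \ref{sec:ripple}. A quantity is \emph{negligible} if it is $O(m^{-\infty})$ with all its derivatives.

\subsection{Kelvin-Helmholtz modes}
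Fix a profile $V(z)$. Let $k=(\cos\phi,\sin\phi)$, $e=k^\perp$, $c\in\R$ and $y>0$. Put
\[Z=k\cdot V-c-\ii y,\qquad\zeta=\int_0^zZ^{-2},\qquad D=\zeta(1).\]
A wave with direction $k$ and phase speed $c$, whose growth and damping rates per unit wave number add up to $y$, is governed by
\begin{equation}\label{eq:lin}
\ii Zu+wV'+\ii kq=\mathsf f,\qquad w'=-\ii k\cdot u,\qquad w(0)=w(1)=0.
\end{equation}
With $w=\ii Z\zeta_{\mathsf f}$, this is solved by
\begin{equation}\label{eq:sol}
\zeta_{\mathsf f}=\int_0^z\frac{q+\ii k\cdot\mathsf f}{Z^2},\qquad u=-\zeta_{\mathsf f}V'-\frac{kq+\ii\mathsf f}Z,\qquad qD+\ii\av{k\cdot\mathsf f\,Z^{-2}}=0.
\end{equation}
So \eqref{eq:lin} is uniquely solvable when $D\neq0$. At a \emph{root} $D=0$ there is the mode
\[u_*=-Z(0)(\zeta V'+k/Z),\qquad w_*=\ii Z(0)Z\zeta.\]
An integration by parts gives $\av{k\cdot u_*Z^{-2}}=-Z(0)\pa_cD$. At a simple root, every $\mathsf f$ is therefore a multiple of $u_*$ plus a source for which \eqref{eq:lin} is solvable.

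The stress of the mode is
\begin{equation}\label{eq:stress}
\tau_*=-\Re(\bar w_*u_*)=|Z(0)|^2\Big(y|\zeta|^2V'+k\Im\big(\bar\zeta\bar Z/Z\big)\Big).
\end{equation}
If $V$ is affine near $z=0$, then there $\zeta=z/(Z(0)Z)$, and
\begin{equation}\label{eq:wall}
\tau_*=z^2\,\frac y{|Z|^2}\,e\,(e\cdot V').
\end{equation}
We view $V$ as a closed plane curve. The critical layers of the mode are the points where the line $\{v:k\cdot v=c\}$ crosses this curve.

\section{The cone of stresses}\label{sec:cone}

\subsection{The reference curve}
Let $p_1,p_2,p_3$ be the vertices of an equilateral triangle centered at $0$. At each $p_i$ place a stack of $26$ short, equally spaced segments parallel to $p_{i+1}-p_i$, with midpoints on the normal through $p_i$. The width of a stack is much smaller than the length of its segments. Place one more short segment on a median, centered at $0$.

Let $F_0:\T\to\R^2$ be a smooth embedding into a fixed disc, which runs through each segment at constant speed and has $F_0(0)=0$. The central segment is the image of the \emph{wall arc} $I_0=[-2z_0,2z_0]$. The other segments are the images of arcs $I_1,\dots,I_{78}$, numbered consecutively across each stack. Let $\bt_l$ be the direction of the stack containing $I_l$, and $\bn_l$ the normal pointing toward increasing $l$. Fix an interval $I_*$, disjoint from all these arcs, on which $F_0$ is not straight.

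Split each stack into two \emph{stations} of $13$ consecutive arcs, one of parity $0$ and one of parity $1$. The first and last arcs of a station are denoted by $I_\pm$, and their open middle thirds are its \emph{cores}. The six arcs in even positions are its \emph{clock arcs}. The \emph{straight set} $\cS$ is the union of $I_0$ and all the closed clock arcs.

Let $Y$ be a curve close to $F_0$ in $C^1$. A line $(\phi,c)$ is \emph{admissible} for a station if it is transversal to $Y$, crosses both cores, and has $k\cdot\bt_\pm>0$. It then crosses all $13$ arcs of the station in their middle halves. By Sard's lemma, the non-transversal lines through a given point of $Y$ form a closed null set. Since the stacks are thin, for each parity:
\begin{enumerate}
\item[(G1)] every point $Y(z)$ lies on an admissible line of a station that does not contain it;
\item[(G2)] the line containing any arc of $F_0(\cS)$ crosses both cores of some station.
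\end{enumerate}
Fix a parity. Let $\mathcal O$ be the disjoint union of the sets of admissible lines of its three stations.

\subsection{The stress operator}
Let $Y\in C^2$ be affine on $I_0$. For a line in $\mathcal O$ with crossings $z_i$, put
\[U=k\cdot Y,\qquad\varpi=(U(0)-c)^2,\qquad d_i=\pi U''(z_i)/|U'(z_i)|^3.\]
Let $a,X$ be real, continuous and compactly supported in $\mathcal O$. At the crossings with $I_\pm$ set $X_+=a\sum_id_i+X$ and $X_-=-X$. At all other crossings set $X_i=0$. Define $\cT(a,X)=(\tau,H)$ by
\begin{align}
\tau(z)&=\int\varpi a\,\frac{\pi e(e\cdot Y')}{U'^2}\Big|_{c=U(z)}\dd\phi+\iint\varpi k\sum_{0\le z_i<z}(ad_i-X_i)\dd c\dd\phi,\label{eq:T}\\
H(z)&=\int\varpi X_\pm\frac{e(e\cdot Y')|U'|}{k\cdot\bt_\pm}\Big|_{c=U(z)}\dd\phi,\qquad z\text{ in a core}.\label{eq:H}
\end{align}
The second integral in \eqref{eq:T} vanishes on $I_0$, so $\tau\in\mathcal X$. In Section \ref{sec:ripple}, $\tau$ will be the mean stress of modes with density $a$, and $H$ their effect on the ripples.

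It is easiest to study $\cT$ on a rough curve. Put $F_r=F_0+\epsilon_r\chi_rW$. Here $\epsilon_r$ is small, $\chi_r$ is smooth and vanishes exactly on $\cS$, and the components of $W''$ are Weierstrass functions with H\"older exponents $\frac13$ and $\frac23$. These exponents are sharp on every interval \cite{Ha}. Hence:
\begin{equation}\label{eq:rough}
\text{on an interval outside $\cS$, if $b\in C^1$ and $b\cdot F_r''\in C^1$, then $b=0$.}
\end{equation}

\begin{lemma}\label{lem:dense}
Let $Y=F_r$, and let $C_0$ be the space of continuous vector fields on the cores that vanish at the endpoints.
\begin{enumerate}
\item[(i)] $\cT$ has dense range in $\mathcal X\times C_0$. The map $X\mapsto H$, with $a=0$, has dense range in $C_0$.
\item[(ii)] Let $\xi\in\mathcal X^*$ be supported in $\cS$ and annihilate the constants on each clock arc. Suppose that $\xi$ is nonnegative on the first integral in \eqref{eq:T} for all $a\ge0$. Then $\xi=0$ on the clock arcs. On $I_0$, either $\xi=0$ or $\xi(z^2F_0'(0))>0$.
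\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{sec:app}.

\begin{proposition}\label{prop:cone}
There are a smooth embedding $F$ equal to $F_0$ on $\cS$, a number $\eps_0>0$, and smooth stresses $\tau^0,\tau^1\in\mathcal X$ with
\begin{equation}\label{eq:half}
(\tau^{\mathsf p})'=F/2\quad\text{on }\cS,\qquad\mathsf p=0,1,
\end{equation}
such that the following holds for each parity $\mathsf p$. Let $Y$ be smooth and affine on $I_0$, with $\|Y-F\|_{C^2}<\eps_0$.
\begin{enumerate}
\item[(i)] There is a compact set $\K\subset\mathcal O$, whose interior contains lines as in \emph{(G1)} for every $z$. Both $\cT$ and $X\mapsto H$ have linear right inverses with values supported in $\K$, defined when $H$ is supported on the crossings of $\K$. They are bounded in every $C^j$.
\item[(ii)] If $\tau$ is smooth and $\|\tau-\tau^{\mathsf p}\|_*<\eps_0$, then $(\tau,0)=\cT(a,X)$ for smooth $a\ge0$ and $X$, with $a\ge\eps_0$ near $\K$.
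\end{enumerate}
When lines are labeled by their crossings with $I_\pm$, all supports lie in fixed compact sets. The solutions depend smoothly on $Y$ and $\tau$.
\end{proposition}

\begin{proof}
Start with $Y=F_r$. The vectors $e(e\cdot Y')$ span $\R^2$ on any interval of $\phi$. By (G1) and a partition of unity, we can choose $a$ as a sum of terms $(\tau/\sin^2\pi z)(z_i)\cdot\mathbf k(z_i,\phi)$ so that the crossing $z_i=z$ contributes exactly $\tau(z)$ to the first integral in \eqref{eq:T}. In the same way we choose $X$ to produce $H$, keeping the crossing with the opposite core in a fixed compact set. Call this map $R_0$.

The lines through $Y(z)$ are parametrized locally by any other crossing. So the other crossings contribute integral operators with continuous kernels. The second integral in \eqref{eq:T} gains one derivative. Therefore $\cT R_0$ is the identity plus a compact operator.

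By Lemma \ref{lem:dense}(i), we can add to $R_0$ a finite-rank operator with smooth compactly supported values so that $\|\cT R-\mathrm{Id}\|<\frac14$. A Neumann series gives a right inverse. On the cores, the range of $\cT R-\mathrm{Id}$ is supported in a fixed compact set, which gives $\K$. The map $X\mapsto H$ is treated in the same way.

The operator $\cT R$ depends continuously on $Y\in C^2$ in operator norm, so the construction persists near $F_r$. For smooth $Y$, $\cT R-\mathrm{Id}$ gains a derivative, which gives the $C^j$ bounds.

Return to $Y=F_r$, and consider the convex cone
\[\mathcal C=\{\tau:(\tau,0)=\cT(a,X),\ a\ge0\}.\]
For every $a$ there is an $X$ with $H=0$. Taking $a_1\ge0$ equal to $1$ near $\K$ gives a point $\tau_1$ in the interior of $\mathcal C$.

Suppose this interior misses the affine set $\{\tau'=F_0/2\text{ on }\cS\}$. By the Hahn-Banach theorem, some $\xi\ne0$ is nonnegative on $\mathcal C$ and nonpositive on that set. Then $\xi$ is supported in $\cS$ and annihilates constants on the clock arcs. It thus annihilates the second integral in \eqref{eq:T}, which is constant on each clock arc and zero on $I_0$. On $I_0$, the elements of the affine set equal $z^2F_0'(0)/4$. This contradicts Lemma \ref{lem:dense}(ii).

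Hence there is a smooth interior point $\tau^{\mathsf p}$ satisfying \eqref{eq:half}. Since $\tau^{\mathsf p}-\epsilon\tau_1\in\mathcal C$ for small $\epsilon$, it is represented with $a\ge\epsilon$ near $\K$. Smooth this representation, let $F$ be a smooth curve close to $F_r$ in $C^2$ and equal to it on $\cS$, and remove the small errors by (i).
\end{proof}

\section{The mean flow}\label{sec:mean}
Put $\Pi[u]=\av{F\otimes u+u\otimes F}$. The functions $1,F_1,F_2$ are independent on $I_*$. So there is a linear map $\mathsf Q$, from symmetric matrices to smooth mean-zero fields supported in $I_*$, with $\Pi[\mathsf Q\Sigma]=\Sigma$.

Given $\beta,\eps>0$ and $\lambda>1$, define $R(x,t)$ by $|(\eps x/R,\,t/R^{1+\beta})|=1$. Let $\chi_n=\chi(\log_\lambda R+n)$, where $\chi$ is supported in $(-0.6,0.6)$ and $\sum\chi_n^2=1$. The support of $\chi_n$ is \emph{shell $n$}, and its parity is $\mathsf p(n)=n\bmod2$. In the \emph{units of shell $n$}, we measure $x$, $t$ and $V$ in multiples of $\ell$, $\ell^{1+\beta}$ and $\ell^{-\beta}$, where $\ell=\lambda^{-n}$.

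\begin{proposition}\label{prop:mean}
There are $\beta\in(0,\frac14)$, $\eps$ and $\lambda$, with $\lambda^\beta\le2$, and functions $Y^0(x,z,t)$ and $S(x,t)$ with the following properties. They are smooth for $t\le0$ and $(x,t)\ne0$, and are the same in the units of any two shells of equal parity. Moreover:
\begin{enumerate}
\item[(i)] $\nabla\cdot\av{Y^0}=0$, and $Y^0=\rho(x,t)F+\nabla S$ on $\cS$;
\item[(ii)] in the units of each shell, $\|Y^0-F\|_{C^2_z}<\eps_0/2$;
\item[(iii)] with $p^0=-\pa_tS-\frac12|\nabla S|^2$, there is a function $\mathsf a(x,t)>0$ such that
\[\E_0(Y^0,p^0)=\pa_z\Big[\mathsf a\Big(\sum_n\chi_n^2\tau^{\mathsf p(n)}+\tau^{\rm err}\Big)\Big],\qquad\|\tau^{\rm err}\|_*<\eps_0/2.\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a linear block.} Let $\mathcal L(u,q)=\pa_tu+F\cdot\nabla u+w[u]F'+\nabla q$. If $\nabla\cdot\av u=0$, its vertical mean is $\pa_t\av u+\nabla\cdot\Pi[u]+\nabla q$. For each parity we construct $u=u^1+u^2+u^3+u^4$, compactly supported in $\{t\le0\}$.

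Take $\kappa\in C_c^\infty(1,2)$ with $\int\kappa(\varrho)\dd\varrho/\varrho=1$. Let $\varphi(\mathsf y,t)$ solve $\pa_t\varphi=\varrho\kappa(\varrho)$, $\varrho=|(\mathsf y,t)|$, with $\varphi=0$ for $t\le-2$. Then $\Delta\varphi(0,0)=2\int(\varrho\kappa)'\dd\varrho/\varrho=2$. With $\Sigma=\Pi[(\tau^{\mathsf p})']$, set
\[u^1=(\Delta\varphi)(\eps x,t)\,(\tau^{\mathsf p})',\qquad q=-(\Sigma:\nabla^2\varphi)(\eps x,t),\]
\[s=-\int_{-\infty}^tq,\qquad\mathbf b=-\int_{-\infty}^t\big(\nabla\cdot\Pi[u^1]+\nabla q\big),\qquad u^2=\chi_*\mathbf b+(1-\chi_*)\nabla s.\]
Here $\chi_*\in C_c^\infty(I_*)$ has mean $1$. The field $\mathbf b$ is divergence free. The field $u^2$ is $O(\eps)$ and vanishes at $x=0$.

Next choose $\psi(x,z)$, compactly supported in $x$, with $\nabla^\perp\Delta\psi(0,z)=F-2(\tau^{\mathsf p})'$. By \eqref{eq:half} we can take $\psi=0$ on $\cS$. For $T_0$ large and a cutoff $\chi_0$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$, set
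\[u^3=\chi_0(t/T_0)\,(\nabla^\perp\Delta\psi)(x-tF(z),z).\]
Then $w[u^3]=0$, and $\mathcal L(u^3,0)=T_0^{-1}\chi_0'\nabla^\perp\Delta\psi$ is supported where $|t|\ge T_0/2$. At such times, for fixed $x$, it is supported on a set of heights of measure $O(1/T_0)$. So its primitive in $z$ is $O(T_0^{-2})$. Its mean is $\nabla\cdot B$, where $B$ is symmetric and $O(T_0^{-2})$ with all derivatives. Finally put $u^4=-\mathsf Q(B+\Pi[u^2])$.

By construction $\mathcal L(u,q)$ has zero mean. It vanishes at $z=0$, because $F(0)=0$. Also
\begin{equation}\label{eq:block}
u(0,z,0)=F(z),\qquad\int_0^z\mathcal L(u,q)=(\pa_t\Delta\varphi)(\eps x,t)\,\tau^{\mathsf p}+\mathrm{err}.
\end{equation}
Here $\|\mathrm{err}\|_*$ is bounded by $C\eps$ on $\{|\eps x|,|t|\le2\}$, plus $CT_0^{-2}$ on $\{T_0/2\le|t|\le T_0,\ |x|\le CT_0\}$.

\emph{Step 2: superposition over scales.} For a block quantity $G$ with versions $G^0,G^1$, write
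\[\mathcal I_\sigma G=\beta\int_0^\infty\ell^{-\sigma}\sum_n\chi(\log_\lambda\ell+n)^2\,G^{\mathsf p(n)}\Big(\frac x\ell,z,\frac t{\ell^{1+\beta}}\Big)\frac{\mathrm d\ell}\ell.\]
Put $V^0=\mathcal I_\beta u$, $\Pi=\mathcal I_{2\beta}\Pi[u]$ and $S=\mathcal I_{\beta-1}(s-s(0,0))$. Then $\pa_t\av{V^0}+\nabla\cdot\Pi=\nabla\pa_tS$, and $V^0$ satisfies (i).

Rescale a given point to $R=1$. Since $u$ vanishes for small $\ell$ and equals $F+O(1/\ell)$ for large $\ell$, we have
\[V^0=F+\beta u^\sharp+O(\beta^2),\qquad\Pi=\av{F\otimes F}+\beta\,\Pi[u^\sharp]+O(\beta^2)\]
in every $C^j$, with $u^\sharp$ bounded. By the implicit function theorem there is $Y^0=V^0+\mathsf Q\Sigma^0$, with $\Sigma^0=O(\beta^2)$, such that
\[\av{Y^0\otimes Y^0}=\Pi+\tfrac12|\nabla S|^2\,\mathrm{Id}.\]
Then $\E_0(Y^0,p^0)$ has zero mean and vanishes at $z=0$. It equals $\mathcal I_{1+2\beta}\mathcal L(u,q)+O(\beta^2)$.

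It remains to integrate \eqref{eq:block} against $\mathrm d\ell/\ell^2$, with $\beta=0$. The errors contribute $O(\eps+1/T_0)$. Without the cutoffs in $\ell$, the coefficient of $\tau^{\mathsf p}$ would integrate to
\[\Delta_{\mathsf y}\varrho=\frac{2t^2+|\mathsf y|^2}{\varrho^3}\in[1,2]\qquad\text{at }\varrho=1.\]
With the cutoffs, the main term is $\Delta_{\mathsf y}\varrho\sum\chi_n^2\tau^{\mathsf p(n)}+O(1/\log\lambda)$. Choose $T_0$, $1/\eps$ and $\lambda$ large, and then $\beta$ small.
\end{proof}

\section{Ripples and their modes}\label{sec:ripple}
Let $1<\alpha<1+\beta/2$. In the units of shell $n$ the viscosity is $\nu=\lambda^{-n(1+\beta-\alpha)}$, which tends to $0$. Define
\begin{equation}\label{eq:par}
m=\nu^{-1/(L+1)},\qquad K=m^L,\qquad h=m^{-L/(\alpha-1)},
\end{equation}
where $L$ is an absolute constant fixed in Section \ref{sec:pulse}. The values of $m$ in adjacent shells differ by a factor at most $2$. We also use a large accuracy $P$, and a number $\delta>0$ that is small depending on $P$. We treat only $n\ge n_0$, with $n_0$ chosen last. Multiplicative constants may depend on $\alpha$ and $\delta$, but the exponents of $m$ in our bounds are uniform in $\alpha$.

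\subsection{Ripples and clocks}
On each arc $I_l$ of parity $\mathsf p(n)$ we add, in the units of shell $n$, the ripple
\[g_l=m^{-2}G_l\,\mathsf A_l\cos\big(m\Theta_l(z)+m\,\bt_l\cdot x\big)\,\bt_l,\qquad G_l=m^{\frac1{10}+\delta l},\]
\[\mathsf A_l=\tilde\chi_n(x,t)\,\mathsf s_l(z)\big(1+K^{-3/4}\mathsf s_l^*(z)\Psi_l(x,t)\big).\]
The cutoff $\tilde\chi_n$ equals $1$ near shell $n$ and is supported where $|\log_\lambda R+n|<0.8$. The functions $\mathsf s_l,\mathsf s_l^*\in C_c^\infty(I_l)$ equal $1$ on the middle half, and $\int\mathsf s_l^2\mathsf s_l^*=0$. The phase $\Theta_l$ is a small polynomial perturbation of $\Lambda_0^lz$, with $\Lambda_0$ large.

We set $\Psi_l=0$ unless $I_l$ is a clock arc. On a clock arc, $v_l=\bn_l\cdot Y^0$ does not depend on $z$. Split the six clock arcs of a station into two consecutive triples. For the first triple put
\[\Psi_l=\sum_{j\text{ even}}\chi_1(K^{1/2}t-j)\,\psi_1(\varsigma_l),\qquad\varsigma_l=K\bn_l\cdot x-Kv_l(x,t)(t-jK^{-1/2})+\mathrm{const}_l,\]
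and for the second sum over odd $j$. Here $\chi_1$ is supported in $(-1,1)$ and equals $1$ on $[-0.6,0.6]$. The function $\psi_1$ is $2\pi$-periodic with mean zero, and $\psi_1'=-1$ at distance at least $\pi/10$ from $2\pi\Z$. On $I_l$ we have
\begin{equation}\label{eq:stream}
(\pa_t+Y^0\cdot\nabla)\Psi_l=O(K^{1/2}),\qquad\bt_l\cdot\nabla\Psi_l=O(K^{1/2}).
\end{equation}

We say that clock $l$ \emph{runs} where $\chi_1=1$ and $\psi_1'(\varsigma_l)=-1$. Within a triple the $v_l$ are equally spaced, so we can choose the constants to make the second difference of the $\varsigma_l$ equal to $\pi$. The three phases are then never all within $\pi/8$ of $2\pi\Z$. Hence each station has a partition of unity $\sum_b\chi_b(x,t)^2=1$ such that clock $b$ runs on the support of $\chi_b$. Each derivative of $\chi_b$ costs a factor $O(K)$.

Let $g$ be the sum of all ripples. Its vertical mean is negligible. The viscous terms in the wall equation and in the mean equation are accounted for by
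\[p^1=p^0-\nu\lh^\alpha S,\qquad\Pi_\nu=\nu\lh^\alpha S\,\mathrm{Id}+\nu\lh^{\alpha-2}\big(\nabla\av{Y^0}+\nabla\av{Y^0}^T\big).\]
Since $\pa_tS$ and $\pa_tY^0$ are locally integrable in $x$, uniformly in $t$, the tensor $\Pi_\nu$ is $O(\nu)$ in $C^1_tC^j_x$ for every $j$. Mollify it over past times at scale $m^{-P}$, shell by shell, and call the result $\tilde\Pi_\nu$. By the implicit function theorem, choose $\Sigma$ so that
\[V^1=Y+g,\qquad Y=Y^0-\av g+\mathsf Q\Sigma\]
satisfies $\av{V^1\otimes V^1}=\av{Y^0\otimes Y^0}+\tilde\Pi_\nu$. Because $\int\mathsf s_l^2\mathsf s_l^*=0$, the clocks enter $\av{g\otimes g}$ only at order $K^{-3/2}$, up to negligible terms. Thus $\Sigma\to0$ in $C^1_{x,t}$.

\begin{lemma}\label{lem:res}
We have $\E_\nu(V^1,p^1)=\pa_z\sum_n\chi_n^2\tau_n+O(m^{-P})$, where
\[\tau_n=\mathsf a\,(\tau^{\mathsf p(n)}+\tilde\tau^{\rm err})+\sum_l\sum_{j=1,2}\Re\big(r_{l,j}e^{\ii jm\Theta_l}\big),\qquad\|\tilde\tau^{\rm err}\|_*<\eps_0.\]
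The $r_{l,j}$ are supported inside $I_l$. The functions $Y$, $\tilde\tau^{\rm err}$ and $m\,r_{l,j}$ are bounded in every $C^j_z$, and each of their $x$-derivatives costs at most $O(mK)$. They are Lipschitz in $t$, with constants polynomial in $m$.
\end{lemma}

\begin{proof}
Up to $O(m^{-P})$, the residual has zero mean and vanishes at $z=0$. By \eqref{eq:stream} and $\nu K^{\alpha-3/4}\le1$, the terms containing $g$ have size $O(G_l/m)$. They are harmonics of $m\Theta_l$ of order at most two, and we integrate them in $z$. Each ripple oscillates in $x$ with frequency at least a constant times $m$, so $\lh^\alpha g_l$ is negligible away from the support of $\tilde\chi_n$. The remaining new terms tend to $0$ in every $C^j_z$.
\end{proof}

The aim of this section is to write $\tau_n$ as a positive combination of the stresses \eqref{eq:stress}.

\begin{proposition}\label{prop:static}
Given $P$, one can choose $\delta$ and the $\Theta_l$ so that the following holds. Fix $(x,t)$ in shell $n$ and one clock arc $I_b$ in each station of parity $\mathsf p(n)$. There is a weight $\mathsf b^2$ on the roots of $D$ for $V^1$ such that
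\[\int\sum_{\rm roots}\mathsf b^2\,\tau_*\dd\phi=\tau_n+O(m^{-P})\quad\text{in }C^0_z.\]
The weight is supported on the simple roots of Section \ref{sec:roots}, and $|\mathsf b|\le m$. Each derivative of $\mathsf b$ along a root costs at most $O(m^2)$ in $\phi$ and $O(m^2K)$ in $x$.
\end{proposition}

The point $(x,t)$ is a parameter in the rest of this section. For ripples of an adjacent shell, we absorb the constant changes of frequency and amplitude into $\Theta_l$ and $\mathsf A_l$. A function is \emph{slow} if its $j$th derivatives are $O(m^{C\delta(j+1)})$, with $C$ independent of $\delta$. All expansions are truncated when the remainder is $O(m^{-P})$. We work on small open sets of lines, and glue with a partition of unity by squares.

\subsection{The roots}\label{sec:roots}
Write $y=\eta/m$, with $\eta\simeq\log m$. For a crossing $z_i\in I_l$, $l\ge1$, of an admissible line with $Y$, define
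\[\vartheta_i=\operatorname{sgn}U'(z_i)\,\big(m\Theta_l(z_i)+m\,\bt_l\cdot x\big),\qquad\kappa_i=\frac{\Theta_l'}{|U'|}(z_i),\qquad\cP_i=e^{\ii\vartheta_i-\kappa_i\eta},\]
\[\gamma_i=\frac{\pi\mathsf A_l\Theta_l'^2\,k\cdot\bt_l}{|U'|^3}(z_i),\qquad E_i=\ii G_l\gamma_i\cP_i.\]

Expand $Z^{-2}$ in powers of $k\cdot g$ around $Z_0=U-c-\ii y$. Each power gains $|g|/y\le m^{-9/10+O(\delta)}$. Near $z_i$ use the variable $s=\Theta_l(z)-\Theta_l(z_i)$, or $s=z-z_i$ if there is no ripple. Then $|Z_0|\simeq|s|+y$, and derivatives of $Z_0$ in $(z_i,\phi,\eta)$ at fixed $s$ obey the same upper bound.

It follows that $D$, $\zeta$ and $\tau_*$ are trigonometric polynomials in the $\vartheta_i$, with coefficients that are slow in $(z_i,\phi,\eta)$ at fixed $s$. Away from the crossings, the coefficients are slow functions times harmonics of $m\Theta_l(z)$. Computing the term linear in $g$ by residues gives
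\begin{equation}\label{eq:D}
D=D_0+\sum_iE_i+O\big(m^{-4/5+O(\delta)}\big).
\end{equation}
Here $D_0$ is the smooth limit of $\av{Z_0^{-2}}$ as $y\to0$, and $\Im D_0=-\sum d_i$.

Near a crossing, $\int Z_0^{-2}=-1/(U'Z_0)-\int U''/(U'^2Z_0)$. Inserting this in \eqref{eq:stress} gives
\begin{equation}\label{eq:kernel}
\tau_*=\varpi\Big(\frac{y\,e(e\cdot Y')}{U'^2|Z_0|^2}+k\sum_{z_i<z}(d_i-\Im E_i)\Big)+\mathrm{rem}.
\end{equation}
The first term is present only near the crossings. The remainder and its slow derivatives are $O(m^{-4/5+O(\delta)})$ in $L^1(\mathrm dc)$. Indeed, the terms of order zero and one in $g$ are bounded by $G_ly/(|s|+y)$ up to logarithms and factors $m^{O(\delta)}$. The terms of order $j\ge2$ have norm $m^{1-9j/10+O(\delta)}$.

Near the wall we use the exact formula \eqref{eq:wall} instead, so all terms there carry the factor $z^2$. If a crossing lies in $|z|<z_0/2$, then \eqref{eq:kernel} still holds for $z_0\le z\le1-z_0$. This follows from $Z(0)\zeta=z_0/Z(z_0)+Z(0)\int_{z_0}^zZ^{-2}$.

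Let $b$ and $b'$ index the crossings with the chosen clock arc $I_b$ and with $I_{b-1}$. For $\Lambda_0$ large, $\kappa_i$ increases by a factor at least $100$ when the number of the arc increases. We have $|E_b|=|E_{b'}|$ at
\[\eta=\frac{\delta\log m}{\kappa_b-\kappa_{b'}}+O(1).\]
At this height $|E_b|=m^{1/10+O(\delta)}$, and all other $E_i$ are $O(m^{-\delta/2}|E_b|)$.

Regard the $\vartheta_i$ as independent angles. By the implicit function theorem, $D=0$ determines $\eta$ and
\begin{equation}\label{eq:root}
\vartheta_b=\vartheta_{b'}+\pi+\Phi,\qquad\Phi=O(m^{-\delta/2}),
\end{equation}
as functions of the line and of the angles $\vartheta_i$, $i\ne b$. Let $\mathbb E$ be the average over these free angles.

Call $\sum n_i$ the \emph{degree} of $e^{\ii n\cdot\vartheta}$. The ratios $E_i/E_{b'}$ have degree zero. In the Taylor expansions of $\eta$ and $\Phi$, each unit of degree therefore costs a factor $m^{-1/11}$. These are the roots we use. They are simple, and
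\begin{equation}\label{eq:Dc}
\pa_cD=\ii m(\kappa_b-\kappa_{b'})E_b\,\big(1+O(m^{-\delta/3})\big).
\end{equation}

\subsection{Prescribing moments}
\begin{lemma}\label{lem:mom}
Fix $J\ge2$. Let $a$ be a real slow function of the line, and let $M_{i,j}$, $1\le j\le J$, be complex slow functions with
\begin{equation}\label{eq:constr}
aD_0+\ii\sum_i\gamma_iM_{i,1}=0.
\end{equation}
There is a real function $W$ of the line and the free angles, pointwise linear in $(a,M)$, such that
\[W=a+O(m^{-1/10+O(\delta)}),\qquad\mathbb EW=a,\qquad G_l\,\mathbb E(W\cP_i^j)=M_{i,j}+O(m^{-1/2}).\]
Its Fourier coefficients are slow. Those of degree $\pm j$, $j>J$, are $O(m^{-1/10-(j-J)/11+O(\delta)})$.
\end{lemma}

\begin{proof}
Let $\mathsf e^2=\sum_{i\ne b,b'}|E_i|^2$. The other arcs of the station carry ripples, so $\mathsf e\ge m^{1/10-O(\delta)}$. On a root, for $j\ge2$,
\[E_b^j-(-E_{b'})^j=-j(-E_{b'})^{j-1}\Big(\sum_{i\ne b,b'}E_i+o(\mathsf e)\Big).\]
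Consider the constant $1$, the functions $\cP_i^j$ with $i\ne b$, these differences, and their conjugates. After normalization they are asymptotically orthonormal, since their leading characters are distinct.

So we can prescribe exactly the moments against $1$ and against all $\cP_i^j$ other than $\cP_b$. We do so by adding to $a$ a combination of the dual basis. The normalizations lose only $m^{O(\delta)}$. The coefficients are small, because $M/G_l$ and $\mathbb E\cP_i^j$ are $O(m^{-1/10+O(\delta)})$. The last moment, against $\cP_b$, follows from \eqref{eq:D} and \eqref{eq:constr}. The bound on high degrees follows from the cost of a unit of degree.
\end{proof}

\subsection{Summation over the roots}
For fixed $\phi$, the actual roots are the points where $\Upsilon=\vartheta_b-\vartheta_{b'}-\pi-\Phi\in2\pi\Z$. We have $\pa_c\Upsilon\simeq m$. Give each root the weight $2\pi W/\pa_c\Upsilon$.

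Along the pencil of lines through $Y(z_i)$, the $\phi$-derivative of $n\cdot\vartheta$ is $m\varrho_{i,n}$, where
\[\varrho_{i,n}=\sum_{i'\ne i}n_{i'}\kappa_{i'}\,e\cdot\big(Y(z_i)-Y(z_{i'})\big).\]
We need these functions to be bounded away from zero for finitely many $n$, whenever some $n_{i'}$ with $i'\ne i$ is nonzero.

\begin{lemma}\label{lem:nonres}
Fix finitely many such $n$. For generic $\Theta_l$, and $Y=Y^0(x,\cdot,t)$, each $\varrho_{i,n}$ has only isolated zeros on every pencil of admissible lines centered at a point of $Y$. This holds for all $(x,t)$.
\end{lemma}

\begin{proof}
If the sum has one nonzero term, it does not vanish, because $Y$ is embedded. Otherwise some term belongs to a crossing $z_{i'}$ other than the center of the pencil. That crossing parametrizes the pencil, so the $5$-jet of $\varrho_{i,n}$ is a submersive function of the coefficients of $\Theta_l$, if the degree of the polynomials is large. The vanishing of this jet imposes six conditions. There are only five variables: $(x,t)$, the center, and $\phi$. Sard's theorem concludes.
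\end{proof}

By compactness, the set where some $|\varrho_{i,n}|$ is small has uniformly small measure on all these pencils. This remains true for our $Y$, since $Y-Y^0\to0$. We remove this set with a smooth cutoff. Weights supported off it are called \emph{nonresonant}.

\begin{lemma}\label{lem:sum}
Let $(a,M)$ be nonresonant, and let $W$ be as in Lemma \ref{lem:mom}. The total stress of the roots is the sum of three parts:
\begin{enumerate}
\item[(i)] the mean stress \eqref{eq:T}, with $X_i=\gamma_i\Re M_{i,1}$;
\item[(ii)] on each $I_l$, the harmonics
\begin{equation}\label{eq:harm}
\frac2{G_l}\Re\int e^{\ii j\vartheta_i}\,\overline{M_{i,j}}\,\varpi\,\frac{\pi e(e\cdot Y')}{U'^2}\Big|_{z_i=z}\dd\phi,\qquad1\le j\le J;
\end{equation}
\item[(iii)] an error which, up to $O(m^{-P})$, is $m^{-1/20}$ times a stress of the form
\begin{equation}\label{eq:class}
r_0\sin^2\pi z+\sum_lG_l^{-1}\sum_{1\le j\le J+20P}\Re\big(r_{l,j}e^{\ii jm\Theta_l}\big),
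\end{equation}
with slow coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
By Poisson summation, the total stress is $\sum_{\mathsf n\in\Z}\iint W\tau_*e^{\ii\mathsf n\Upsilon}\dd c\dd\phi$. The terms with $|\mathsf n|>m^{\delta/4}$ are negligible, by integration by parts in $c$.

In the other terms we expand in the angles. The multi-indices that occur lie within a bounded distance, depending on $P$ and $\delta$, of multiples of the index of $\vartheta_b-\vartheta_{b'}$. Only finitely many nonresonance conditions are therefore needed, since for large multiples the condition for $\vartheta_b-\vartheta_{b'}$ suffices.

Let $z$ be near the crossing $z_i$. Use $(z_i,\phi)$ as variables, and integrate by parts in $\phi$ at fixed $z_i$. This keeps $s$ fixed, so the coefficients are slow. Only the characters $e^{\ii j\vartheta_i}$ survive. If $z$ is near no crossing, only the trivial character survives. We are left with
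\[\sum_j\iint e^{\ii j\vartheta_i}\,\mathbb E\big(e^{-\ii j\vartheta_i}W\tau_*\big)\dd c\dd\phi.\]
Taking $s$ as the variable of integration shows that the $j$th term is a slow function times a $j$th harmonic of $m\Theta_l(z)$.

Now insert \eqref{eq:kernel}. Its first term is a Poisson kernel in $c$, which multiplies $e^{\ii j\vartheta_i}$ by $e^{-|j|\kappa_i\eta}$. This gives the first integral in \eqref{eq:T}, and \eqref{eq:harm}. Its second term gives the second integral in \eqref{eq:T} when $j=0$, because $\mathbb E(W\Im E_i)=\gamma_i\Re M_{i,1}$ up to an admissible error. When $j\ne0$, it gains a factor $1/m$ by oscillation in $c$.

The remainder in \eqref{eq:kernel} and the moment errors are smaller than required in (iii). The harmonics beyond $J$ are controlled by the last assertion of Lemma \ref{lem:mom}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:static}]
The map from $(a,M)$ to the sum of (i) and (ii) has a right inverse on stresses of the form \eqref{eq:class}. It is built in three steps.
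\begin{itemize}
\item Produce the harmonics at each $z\in I_l$ by choosing $M_{i,j}$ on lines of $\K$ given by (G1).
\item Restore \eqref{eq:constr} by changing $M_{+,1}$. This adds a mean stress and first harmonics on the cores.
\item Remove these, and produce the required mean stress, by Proposition \ref{prop:cone}(i).
\end{itemize}
For the last step, note that \eqref{eq:harm} on a core, with $j=1$, is a nonzero multiple of \eqref{eq:H}. The real parts $\gamma_\pm\Re M_{\pm,1}$ are handled by $\cT$. The imaginary parts do not affect the mean stress, and are handled by $X\mapsto H$.

Multiplying by the nonresonance cutoff changes this map by an arbitrarily small amount in $C^0$ operator norm. The change is a smooth multiplier plus an operator that gains a derivative. So we obtain a right inverse with nonresonant values, bounded in every $C^j$. We use a smaller cutoff here than for the leading term, so that the corrections are supported where the latter cutoff equals $1$.

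For the leading term, represent $\mathsf a(\tau^{\mathsf p(n)}+\tilde\tau^{\rm err})$ by Proposition \ref{prop:cone}(ii). Add to $a$ a small multiple of the square of a cutoff that equals $1$ on all supports, and restore \eqref{eq:constr} as above. Multiply by the square of the nonresonance cutoff. Correct the resulting small errors with the right inverse. We now have $(a,M)=\chi^2(\tilde a,\tilde M)$ for a smooth cutoff $\chi$, with $\tilde a$ bounded below.

By Lemmas \ref{lem:res} and \ref{lem:sum}, the remaining error is $m^{-1/20}$ times a stress \eqref{eq:class}. Cancel it with the right inverse, and repeat $20P$ times. The number of harmonics stays bounded in terms of $P$ alone. So $\delta$ can be fixed small enough to absorb all factors $m^{O(\delta)}$, and the $\Theta_l$ are chosen afterwards.

The supports of the harmonics grow by an arbitrarily small amount at each step, so they stay inside the $I_l$. The corrections tend to zero and are supported where $\chi=1$. Hence the final $W$ is $\chi^2$ times a function bounded below, and it has a smooth square root. The derivative bounds follow from those of the phases and from Lemma \ref{lem:res}.
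\end{proof}

Multiply these weights by $\chi_n^2$ and by the products of the $\chi_b^2$, and sum. We have now represented $\sum\chi_n^2\tau_n$, up to $O(m^{-P})$, using only roots whose clock runs.

\section{Wave pulses}\label{sec:pulse}

\subsection{The growth rate}
Consider a wave vector $\xi/h$, with $\xi=|\xi|k$. By \eqref{eq:par}, its viscous damping rate is $|\xi|^\alpha/(mh)$. A root therefore gives the complex frequency $\omega_*/h$, where
\[\omega_*(\xi,x,t)=|\xi|(c+\ii y)-\ii|\xi|^\alpha/m.\]
The growth rate $\Gamma=\Im\omega_*$ vanishes exactly when $|\xi|^{\alpha-1}=\eta$. There $|\xi|=m^{o(1)}$ and $\pa_{|\xi|}\Gamma=-(\alpha-1)y$.

\begin{lemma}\label{lem:clock}
Let $L$ be large. If $\Gamma=0$ and clock $b$ runs, then
\[\mathcal B:=\pa_t\Gamma+\nabla_\xi\Re\omega_*\cdot\nabla_x\Gamma-\nabla_\xi\Gamma\cdot\nabla_x\Re\omega_*\le-K^{1/4}m^{-2}.\]
\end{lemma}

\begin{proof}
Differentiate $D=0$, using \eqref{eq:D} and \eqref{eq:Dc}. With $Y_i=Y(z_i)$, the $\phi$-derivative gives
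\[\nabla_\xi\omega_*=V_g+O(m^{-\delta/3}),\qquad V_g=\frac{\kappa_bY_b-\kappa_{b'}Y_{b'}}{\kappa_b-\kappa_{b'}}\in\R^2.\]
In the $(x,t)$-derivatives, the clocks contribute terms of order $K^{1/4}$, and everything else is bounded by a fixed power of $m$. The clock $b$ dominates the others, so
\[\nabla_{x,t}\,\omega_*=\frac{\ii|\xi|K^{-3/4}}{m(\kappa_b-\kappa_{b'})}\Big(\nabla_{x,t}\Psi_b+O(Km^{-\delta/3})\Big).\]
Since $(\pa_t+V_g\cdot\nabla)\Psi_b=-K\,\bn_b\cdot(V_g-Y_b)+O(K^{1/2})$, we obtain
\[\mathcal B=-\frac{|\xi|K^{1/4}\kappa_{b'}}{m(\kappa_b-\kappa_{b'})^2}\Big(\bn_b\cdot(Y_b-Y_{b'})+o(1)\Big).\]
The bracket is bounded below by the ordering of the stack.
\end{proof}

\subsection{Discretization}
In this subsection and the next, $C_*$ denotes exponents that do not depend on $L$, $P$ or $\alpha$.

Use partitions of unity by squares to localize $(\phi,c)$ to boxes of size $m^{-2}$, and $x$ to patches of radius $K^{-1}m^{-C_*}$. Each piece carries one smooth branch of roots. At a given time, the equation $\Gamma(\nabla\varphi,x,t)=0$ is noncharacteristic, because $|\nabla_\xi\Gamma|\ge m^{-2}$.

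The method of characteristics gives real solutions $\varphi$ on the patch, parametrized by the direction $\phi_0$ of $\nabla\varphi$ at its center. After $x$ is rescaled by the patch size, the bounds on the equation do not involve $K$. Hence each $\phi_0$-derivative costs $m^{C_*}$, and at each $x$ the map $\phi_0\mapsto\phi$ is a diffeomorphism with derivative in $[\frac12,2]$.

Change variables to $\phi_0$, and apply the trapezoidal rule with spacing $m^{-C_*}$, increasing $C_*$ if needed. The integrand is smooth and compactly supported, so the error is negligible. Thus at each time
\begin{equation}\label{eq:disc}
\sum_n\chi_n^2\tau_n=\sum_\iota\mathsf b_\iota^2\,\tau_{*,\iota}+O(m^{-P}).
\end{equation}
At most $m^{C_*}$ terms meet any patch. Each has its own phase $\varphi_\iota$.

We fire these modes one at a time. Put
\[\Delta_0=\sqrt h\,K^{-1/8}m^2,\qquad\Delta=m^{C_*}\Delta_0,\qquad t_j=j\Delta\le-2\Delta.\]
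To each term of \eqref{eq:disc} at time $t_j$ assign a firing time $t_\iota\in[t_j,t_j+\Delta]$. For $C_*$ large, a greedy choice makes the sets $(\text{patch})\times\{|t-t_\iota|\le\Delta_0\}$ pairwise disjoint, also between adjacent shells. From now on $\iota$ includes $j$. We keep $\mathsf b_\iota$ from time $t_j$, and take $\varphi_\iota$ and $\tau_{*,\iota}$ at time $t_\iota$. This changes \eqref{eq:disc} by $\sqrt h$ times a power of $m$.

\subsection{The leading amplitudes}
Define
\[\omega_\iota(x)=\omega_*(\nabla\varphi_\iota,x,t_\iota)\in\R,\qquad\theta_\iota=\varphi_\iota-\omega_\iota(t-t_\iota).\]
Differentiating $\Gamma(\nabla\varphi_\iota,x,t_\iota)=0$ in $x$ shows that the time derivative of $\Gamma(\nabla\theta_\iota,x,t)$ at $t_\iota$ is $\mathcal B$.

The pulses are concentrated in time, while the required stress is not. We absorb the difference in a small correction $v$ of the mean flow. Let $\omega_*^v$ be the frequency for the profile $V^1+v$. Let $\varkappa\ge0$ be smooth and supported in $[2\Delta,4\Delta]$, with $\int\varkappa=1$ and $\Delta\sum_{j\in\Z}\varkappa(t-j\Delta)=1$. We solve
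\begin{align}
\mathcal G_\iota&=\exp\Big(-\frac\ii h\int_{t_\iota}^t\big(\omega_*^v(\nabla\theta_\iota,x,t')-\omega_\iota\big)\dd t'\Big),\qquad\mathcal A_\iota=\mathsf b_\iota\,\mathsf c_\iota\,\mathcal G_\iota,\label{eq:amp}\\
v&=\sum_\iota\tau_{*,\iota}'\int_{-\infty}^t\Big(2|\nabla\varphi_\iota|\,\chi_\iota^2|\mathcal A_\iota|^2-\Delta\,\mathsf b_\iota^2\,\varkappa(t'-t_j)\Big)\dd t'.\label{eq:v}
\end{align}
Here $\chi_\iota=\chi_0((t-t_\iota)/\Delta_0)$. The factor $\mathsf c_\iota(x)>0$ is fixed by $\int2|\nabla\varphi_\iota|\chi_\iota^2|\mathsf c_\iota\mathcal G_\iota|^2\dd t=\Delta$. Each term of $v$ is then supported in a time interval of length $O(\Delta)$, and $\av v=0$.

By \eqref{eq:v}, $\|v\|_{C^1_z}\le\Delta m^{C_*}$. Such a $v$ changes the exponent in \eqref{eq:amp} by at most
\[\Delta_0\Delta m^{C_*}/h=K^{-1/4}m^{C_*}.\]
We now fix $L$ so that this is at most $1/m$. For each $x$, the system \eqref{eq:amp}--\eqref{eq:v} is then a contraction for $v$, in the supremum norm weighted by $1/\Delta$.

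By Lemma \ref{lem:clock}, $|\mathcal G_\iota|\lesssim\exp(-cm^2|t-t_\iota|^2/\Delta_0^2)$. So the cutoff $\chi_\iota$ produces only negligible errors. Differentiating the fixed point equation shows that $\pa_x$, $\pa_z$ and $\sqrt h\,\pa_t$ each cost a power of $m$ on $\mathcal A_\iota$ and on $v/\sqrt h$.

The leading wave is
\begin{equation}\label{eq:wave}
\sqrt h\,\mathcal A_\iota\,u_*\,e^{\ii\theta_\iota/h}+\text{c.c.},
\end{equation}
with its pressure. Here $u_*$ is the mode of $V^1+v$ at $\xi=\nabla\theta_\iota$. By \eqref{eq:stress}, the non-oscillating part of its self-interaction is $-2|\nabla\varphi_\iota||\mathcal A_\iota|^2\tau_{*,\iota}'$, up to $\sqrt h$ times a power of $m$. Adding $\pa_tv$ gives
\[-\sum_\iota\Delta\,\varkappa(t-t_j)\,\mathsf b_\iota^2\,\tau_{*,\iota}'.\]
By \eqref{eq:disc} and the Lipschitz bound in Lemma \ref{lem:res}, this cancels $\pa_z\sum\chi_n^2\tau_n$ for all $t\le0$.

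\subsection{Correction of the oscillating errors}
\begin{proposition}\label{prop:pulse}
Given $N$ and $P$, let $\alpha$ be close enough to $1$. One can correct \eqref{eq:wave} so that the total velocity satisfies $\nabla\cdot\av V=0$, and its residual is bounded in $C^N_{x,z}$ by
\[m^{-P/2}+m^C\sqrt h.\]
Here $C$ depends only on $N$ and $P$, and $P$ is assumed large in terms of $N$. The velocity added to $V^1$ is $O(m^C\sqrt h)$.
\end{proposition}

\begin{proof}
Distinct pulses have disjoint supports, so we treat one of them and drop $\iota$. Say that an amplitude has \emph{order} $r$ if it is supported in the patch and each of its derivatives in $\pa_x,\pa_z,\sqrt h\,\pa_t$ is bounded by $h^{r/2}|\mathcal G|$ times a power of $m$.

By stationary phase, $\lh^\alpha(ue^{\ii j\theta/h})$ is $e^{\ii j\theta/h}$ times a series in $h$ of differential operators applied to $u$. After enough terms, the remainder is $O(h^{N+2})$ everywhere. Multiply the residual by $h$, and write its oscillating part as $\sum_{j\ne0}\mathsf f_je^{\ii j\theta/h}$.

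On the $j$th harmonic, $j\ge1$, the linearized operator is $h\pa_t$ plus $j|\xi|$ times the operator \eqref{eq:lin}, with
\[c=\omega_\iota/|\xi|,\qquad y=j^{\alpha-1}|\xi|^{\alpha-1}/m.\]
All other linear terms carry a factor $h$. In the quadratic terms, orders add.

Each amplitude we introduce has $k\cdot\av u=0$. We make its vertical mean exactly divergence free by writing it as the perpendicular gradient of an oscillating stream function. This adds a term whose order is higher by $2$.

For the wave \eqref{eq:wave}, by \eqref{eq:amp}, $\mathsf f_1$ has order $3$ and $\mathsf f_2$ has order $2$. Suppose that $\mathsf f_1$ has order $r+1$, and that the $\mathsf f_j$, $j\ge2$, have order $r$.

First let $j\ge2$. Only boundedly many $j$ occur, so we may assume $j^{\alpha-1}\le2$. At the height $j^{\alpha-1}\eta$, the term $E_{b'}$ alone dominates \eqref{eq:D}, and $|D|\ge1$. Hence \eqref{eq:sol} removes $\mathsf f_j$ with a correction of order $r$. This leaves errors of order $r+1$ in all harmonics.

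Next split $\mathsf f_1=\mathsf f_\parallel u_*+\mathsf f_\perp$ as in Section \ref{sec:pre}, using \eqref{eq:Dc}. Solve for $\mathsf f_\perp$ by \eqref{eq:sol} at the exact root. Since $\omega_*^v-\omega_\iota$ is $\sqrt h$ times a power of $m$, the error has order $r+2$. Remove $\mathsf f_\parallel u_*$ with the correction
\[-\frac{\mathcal G(t)}h\int_{t_\iota}^t\frac{\mathsf f_\parallel}{\mathcal G}\dd t'\;u_*,\]
which has order $r$. Now $\mathsf f_1$ has order $r+2$, and the other harmonics have order $r+1$.

After $2N+4$ steps, the oscillating residual is $O(m^C\sqrt h)$ in $C^N$. We then multiply the amplitudes by $\chi_\iota$.

The corrections have order at least $2$, so they change the non-oscillating residual by $O(m^C\sqrt h)$. The same bound holds for all terms containing $v$, other than $\pa_tv$. Spatial derivatives of these non-oscillating errors cost only powers of $m$.

Finally, the errors $O(m^{-P})$ from Section \ref{sec:ripple} have $j$th spatial derivatives bounded by $m^{C'(j+1)}$, with $C'$ independent of $P$. By interpolation they are $O(m^{-P/2})$ in $C^N$ when $P$ is large.
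\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
Fix $N$. Passing from the units of shell $n$ to the original ones multiplies the $C^N$ norm of the residual by at most $\lambda^{n(N+2)}$. By \eqref{eq:par} and $\alpha<1+\beta/2$, this is at most $m^{C_N}$, with $C_N$ independent of $\alpha$.

Choose $P>2C_N+2$ large, and then $\delta$. Then choose $\alpha_N$ so close to $1$ that $m^C\sqrt h\le m^{-C_N-1}$ in Proposition \ref{prop:pulse}. This is possible because $h=m^{-L/(\alpha-1)}$. For $\alpha\in(1,\alpha_N)$, choose the $\Theta_l$ and then $n_0$.

The error produced in shell $n$ is now $O(1/m)$ in $C^N$, in the original units. The errors that the ripples, the pulses and $v$ produce in other shells through $\lh^\alpha$ obey the same bound. Each error is continuous up to $t=0$, and $m$ grows geometrically in $n$. The residual therefore belongs to $C_tC^N_{x,z}$ near $(x,t)=0$.

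The velocity is smooth for $t<0$, and up to $t=0$ away from $x=0$. Cut it off in a small neighborhood of $(x,t)=0$, using a stream function for its vertical mean, and cut off the pressure. The new local terms are smooth. Near the origin, the nonlocal effect of the cutoff is smooth in $x$ and $z$, and continuous in $t$.

Now periodize in $x$. This changes $\lh^\alpha V$ by a convolution with a smooth kernel. That term lies in $C_tC^N_{x,z}$ as well. For $Y$, this holds because its $z$-derivatives are $O(R^{-\beta})$. For the ripples and pulses it holds by their oscillation in $x$, and for $v$ by its smallness.

Shift the singular time to $T$, and let $f$ be the residual. The solution vanishes near the initial time. In the units of each shell, $V=Y^0+o(1)$ and $\|Y^0-F\|_{C^0}<\eps_0$. Hence $\sup_z|V|\simeq R^{-\beta}$ near the singular point. The minimum of $R$ at time $t$ is $(T-t)^{1/(1+\beta)}$, which gives the rate in Theorem \ref{thm:main}. \qed

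\appendix
\section{Density of the range of the stress operator}\label{sec:app}
We prove Lemma \ref{lem:dense}, with $Y=F_r$. We identify $\xi\in\mathcal X^*$ with a vector measure $\Xi'$ on $(0,1)$, together with a possible atom at $z=0$.

\begin{proof}[Proof of (ii)]
Fix a clock arc. Let $\theta$ be the angle between a line and this arc, and let $z_i$ be their point of intersection. Take
\[a=\chi(z_i)\,\epsilon^{-1}\psi(\theta/\epsilon),\]
where $\chi,\psi\ge0$ and $\psi$ is supported away from $0$. By (G2), these lines are admissible, except for a null set in each pencil. By dominated convergence the hypothesis applies to $a$.

On the chosen arc, the first integral in \eqref{eq:T} has a tangential part of order $\epsilon^{-2}$, with a fixed sign. Its normal part has order $\epsilon^{-1}$, with the sign of $\theta$. On the rest of $\cS$ it is $O(1)$.

Letting $\epsilon\to0$ shows that the tangential part of $\xi$ is nonnegative on the arc. It annihilates constants, so it vanishes. The next order, with both signs of $\theta$, shows that the normal part vanishes.

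On $I_0$ the same computation applies, with an additional factor $\varpi=O(\epsilon^2)$ in every term. The tangential part of $\xi$ is nonnegative. If it vanishes, so does the normal part.
\end{proof}

\begin{proof}[Proof of (i)]
Let $(\xi,\mu)$ annihilate the range. We use lines with $\varpi\ne0$. On the cores put
\[\rho_\pm=k\cdot\Xi(z_\pm)+\frac{(\mu\cdot e)(e\cdot Y')}{k\cdot\bt_\pm}(z_\pm).\]
Varying $X$ gives $\rho_+=\rho_-=:\rho$. Varying $a$, and using $\sum_i(ad_i-X_i)=0$, gives
\begin{equation}\label{eq:dual}
\sum_i\frac{(\Xi'\cdot e)(e\cdot Y')-(k\cdot Y'')(k\cdot\Xi-\rho)}{|k\cdot Y'|^3}\bigg|_{z_i}=0.
\end{equation}

We use the following averaging principle. Take a term that is a measure in a crossing $z_{i'}$ times a function that is $C^2$ in $\phi$. Integrate it against a test function $\chi(\phi)$, over the lines through a point $v$ near another crossing. The result is $C^2$ in $v$. Indeed, with $z_{i'}$ as the variable of integration, $v$ enters only through the direction of $Y(z_{i'})-v$.

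\emph{Step 1.} The function $(k\cdot\bt_+)\rho_+$ is a quadratic form in $k$, with coefficients depending on $z_+$. By averaging $\rho_-$, these coefficients are $C^2$. So $\rho$ is a $C^2$ function of the line.

This already settles the map $X\mapsto H$, which corresponds to $\xi=0$. In that case the quadratic form is $(\mu\cdot e)(Y'\cdot e)$. If $\mu\ne0$, there is an interval on which its two factors are either always independent or always proportional. In both cases the direction of $Y'$ is $C^2$. Then $Y'^\perp\cdot Y''\in C^1$, which contradicts \eqref{eq:rough}.

\emph{Step 2.} Let $z$ range over a small interval outside $\cS$, and $\phi$ over a small interval given by (G1). Put $r(z,\phi)=k\cdot\Xi(z)-\rho$, evaluated on the line through $Y(z)$. By averaging, the term of \eqref{eq:dual} belonging to $z$ is $C^2$ in $z$, as a distribution in $\phi$. Hence $\Xi'$ is continuous, $r$ is $C^1$, and
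\[G=(\Xi'\cdot e)(e\cdot Y')-(k\cdot Y'')\,r\]
is $C^1$ in $z$, as a distribution in $\phi$.

Test $G$ with any $\chi(z,\phi)$ that is $C^1$ in $z$ and annihilates the two components of $e(e\cdot Y')$. We find that $Y''\cdot\int\chi rk\dd\phi$ is $C^1$. By \eqref{eq:rough}, $\int\chi rk\dd\phi=0$. So $k_1r$ and $k_2r$ are both $e\cdot Y'$ times linear forms in $k$. This forces
\[r=\lambda(z)\,e\cdot Y',\qquad\lambda\in C^1.\]

\emph{Step 3.} Now $\rho=k\cdot\mathsf W$ with $\mathsf W=\Xi+\lambda Y'^\perp$, and Step 1 gives $\mathsf W\in C^2$. Also $G=(e\cdot Y')\,e\cdot(\Xi'-\lambda Y''^\perp)$. Therefore
\[\Xi'-\lambda Y''^\perp=\mathsf W'-\lambda'Y'^\perp-2\lambda Y''^\perp\in C^1.\]
Taking the product with $Y'$ gives $\lambda\,Y'\cdot Y''^\perp\in C^1$. By \eqref{eq:rough}, $\lambda=0$. Thus $r=0$ at every crossing outside $\cS$. Applied on the cores, this gives $\mu=0$.

\emph{Step 4.} It follows that $(\tilde\xi\cdot e)(e\cdot\bt)/(k\cdot\bt)^3$ is $C^2$ in $z$, as a distribution in $\phi$. Here $\bt=Y'/|Y'|$, and $\tilde\xi$ is a nonzero multiple of $\Xi'$. Its derivative with respect to the angle of $\bt$ is
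\[(\tilde\xi\cdot e)\,\frac{(k\cdot\bt)^2+3(e\cdot\bt)^2}{(k\cdot\bt)^4}.\]
If $\tilde\xi\ne0$, this is not a combination of the derivatives with respect to $\tilde\xi$. The inverse function theorem then gives $\bt\in C^2$, which contradicts \eqref{eq:rough}.

So $\xi$ is supported in $\cS$. Since $Y''=0$ on $\cS$ and $r=0$ elsewhere, \eqref{eq:dual} says that $\xi$ annihilates the first integral in \eqref{eq:T}. The computation in the proof of (ii), applied to $\xi$ and $-\xi$, gives $\xi=0$.
\end{proof}

\end{document}
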